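\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\mcm}{\mathcal{M}}
\newcommand{\mcn}{\mathcal{N}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\mcz}{\mathcal{Z}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ob}{\operatorname{Ob}}

\begin{document}

\title[The Severi problem for del Pezzo surfaces]{Anticanonical degenerations and the Severi problem for del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14H10; Secondary 14J26, 14D06}

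\begin{abstract}
We prove that on any complex del Pezzo surface of degree at least two, the integral curves of a given class and a given geometric genus form an irreducible family. To lower the genus, we fix the intersection of the curves with a smooth anticanonical divisor and pass to the boundary of the resulting affine family. There an \'etale cover of the divisor splits off, and the limit is unobstructed. We degenerate this cover along an anticanonical pencil and regenerate. A monodromy argument then reduces the problem to Testa's theorem on rational curves.
\end{abstract}

\maketitle

\section{Introduction}

Curves of fixed genus in a linear system have been studied ever since Severi tried to derive the irreducibility of the moduli of curves from that of a space of plane curves. The plane case was settled by Harris \cite{Harris}, and in arbitrary characteristic by Christ, He and Tyomkin \cite{CHT1}. The question of irreducibility on other surfaces is known as the Severi problem. It has a positive answer for Hirzebruch surfaces \cite{Tyomkin} and for many toric surfaces \cite{CHT2, Lang}, although some toric surfaces carry reducible Severi varieties \cite{LT}. There are also results for primitive classes on K3 and abelian surfaces \cite{BLC, Zahariuc}. For del Pezzo surfaces, Testa \cite{Testa} solved the problem in genus zero. In positive genus, the results known to us on non-toric del Pezzo surfaces require numerical bounds on the number of nodes, as in \cite{GLS}. This paper treats every class and every genus on every del Pezzo surface of degree at least two.

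Let $X$ be a smooth complex projective surface with canonical class $K$, and suppose that $-K$ is ample and $K^2 \geq 2$. For $\beta \in \Pic(X)$, let $V_g(\beta) \subset |\beta|$ be the locus of integral curves of geometric genus $g$. The following is a short form of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:intro}
Every non-empty Severi variety $V_g(\beta)$ is irreducible of dimension $-K\cdot\beta + g - 1$, and its general member is nodal.
\end{thm}

No generality is assumed of $X$. In particular, the theorem holds on every smooth cubic surface.

The main work is to show that every component degenerates to curves of lower genus. Our approach has a parallel in the study of toric hypersurfaces by Diemer, Katzarkov and Kerr \cite{DKK}. They consider \emph{sharpened pencils}, which in the basic case are spanned by a hypersurface and the toric boundary. They push such families to the edge of a compactified parameter space, compute on the elementary one-parameter families which appear there, and \emph{regenerate} the outcome into the interior. Our argument has a similar outline, with a smooth anticanonical curve $E$ in place of the toric boundary.

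The curves in a component of $V_g(\beta)$ which cut a fixed divisor on $E$ form a $g$-dimensional family in an affine space. At infinity they contain $E$. Because $E$ has genus one, a dimension count forces the part of the stable limit lying over $E$ to be \'etale. We show that this limit is a smooth point of the space of stable maps, even though it may involve multiple covers and contracted components. The elementary family is then an anticanonical pencil, along which the \'etale cover acquires a node. Regenerating all the other nodes gives the following consequence of Theorem~\ref{thm:regen}.

\begin{thm}\label{thm:introdeg}
If $g \geq 1$, the closure of each irreducible component of $V_g(\beta)$ contains an irreducible component of $V_{g-1}(\beta)$.
\end{thm}

The division of the proof into a degeneration step and a monodromy step is due to Severi and Harris. Dimension counts for limits containing a fixed curve go back to Caporaso and Harris \cite{CH} and Vakil \cite{Vakil}, and unramified covers of an elliptic curve arise in a similar count of Bujokas \cite{Bujokas} on $E\times\p^1$. For genus zero we rely on Testa's theorem. We do not treat surfaces with $K^2=1$, where Theorem~\ref{thm:intro} is false as stated; see the end of Section~\ref{sec:irred}.

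Throughout, $d(\beta) = -K\cdot\beta$ is the \emph{degree} of $\beta$. We write $\mcm_g(\beta) \subset \Mbar_g(X,\beta)$ for the open locus of stable maps with smooth domain which are birational onto their image. It maps bijectively onto $V_g(\beta)$. A \emph{Severi component} is the closure in $\Mbar_g(X,\beta)$ of an irreducible component of $\mcm_g(\beta)$. The facts we need about del Pezzo surfaces and about deformations of maps are collected in Appendices~\ref{sec:dp} and~\ref{sec:def}.

\section{The boundary degeneration}

This section proves Theorem~\ref{thm:introdeg}. We first describe the limits of a family with fixed boundary and show that they are regular in the sense of Definition~\ref{defn:regular}. We then study \'etale covers along an anticanonical pencil, and conclude by regenerating.

\subsection{Sharpened families}

Fix a Severi component $\mcz$ of genus $g\geq 1$ and class $\beta$, and put $n = d(\beta)$. Curves of degree one are rational, so $n \geq 2$. Choose a very general $E \in |-K|$. It satisfies Lemma~\ref{lem:anti}(iii) and is transverse to the general member of $\mcz$.

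\begin{lem}\label{lem:D}
There are a reduced divisor $D = p_1 + \cdots + p_n$ on $E$ and an irreducible $g$-dimensional subvariety $Y \subset \mcz \cap \mcm_g(\beta)$ whose members all cut $D$ on $E$, such that:
\begin{itemize}
\item[(i)] $\sum a_j p_j$ is linearly equivalent to the restriction of a class on $X$ only if $a_1 = \cdots = a_n$;
\item[(ii)] no non-free rational curve on $X$ meets $D$.
\end{itemize}
\end{lem}

\begin{proof}
Intersecting with $E$ maps an open subset of $\mcz$ to the linear system of $\beta|_E$, which is a $\p^{n-1}$. The source has dimension $n+g-1$ by Corollary~\ref{cor:dim}, and the fibers have dimension at most $g$ by Lemma~\ref{lem:forms}. So the map is dominant with $g$-dimensional fibers.

The ordered divisors in the linear system form a translate of the abelian variety $\{\sum p_j = 0\} \subset E^n$. On it the function $\sum a_jp_j$ is non-constant unless all the $a_j$ are equal. Both $\Pic(X)$ and the set of non-free rational curves are countable, so a very general $D$ satisfies (i) and (ii). Take $Y$ to be a component of the fiber over $D$.
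\end{proof}

By (i), an integral curve $A \neq E$ of degree less than $n$ meets $E$ somewhere outside $D$.

We call $Y$ a \emph{sharpened family}. Its members lie in the linear subsystem of curves through $D$, in which the curves containing $E$ form a hyperplane. Since $g \geq 1$, the closure of the image of $Y$ meets this hyperplane in a non-empty set of dimension $g-1$. Choose an irreducible locally closed subset $B$ of the closure $\overline{Y} \subset \Mbar_g(X,\beta)$ which dominates a component of this set. After shrinking $B$ and passing to a finite cover, the components of the domain and all the discrete data below are constant along $B$. Let $f : C \to X$ be a general point of $B$.

\begin{defn}
A \emph{block} of $f$ is a connected component of $f^{-1}(E)$ which maps onto $E$. An \emph{outer component} is an irreducible component $C_i$ of $C$ which is not contracted and does not map to $E$. We write $A_i = f(C_i)$, and $B_i$ for the family of curves swept out by $A_i$ as $f$ moves in $B$.
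\end{defn}

By construction there is at least one block. Hence $d(A_i) < n$ for all $i$.

\begin{prop}\label{prop:shape}
The map $f$ has the following form.
\begin{itemize}
\item[(i)] Each block consists of a smooth genus one curve, \'etale over $E$, and trees of contracted rational curves, each attached to it at one point.
\item[(ii)] Every component of $C$ outside the blocks is a smooth outer component. The nodes of $C$ on $C_i$ all lie on blocks, and they form the non-empty set $T_i = C_i \cap f^{-1}(E \setminus D)$.
\item[(iii)] The map $C_i \to A_i$ is birational unless $C_i$ is rational.
\item[(iv)] The map $B \to \prod B_i$ is dominant. The forms of Lemma~\ref{lem:forms}, pulled back to $C_i$, identify the tangent space of $B_i$ with $H^0(C_i, K_{C_i}(T_i))$.
\end{itemize}
\end{prop}

\begin{proof}
Let $g_i$ be the geometric genus of $C_i$, and let $t_i$ be the number of its points lying on blocks. Any other point of $C_i$ over $E$ belongs to a connected component of $f^{-1}(E)$ which is contracted to a point. By Lemma~\ref{lem:cons}, nearby members of $Y$ meet $E$ near that point, so the point is in $D$.

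Let $h_i$ be the genus of the normalization $\tilde A_i$ of $A_i$, and let $\bar t_i$ be the number of its points over $E \setminus D$. We have shown that $1 \leq \bar t_i \leq t_i$, and clearly $h_i \leq g_i$. Lemma~\ref{lem:forms} gives $\dim B_i \leq h_i - 1 + \bar t_i$.

Let $Q$ run over the blocks, and let $R$ run over the connected components of the closure of their complement. Write $t(R)$ for the number of nodes joining $R$ to blocks. A contracted component meeting a block belongs to it, so these nodes lie on outer components. In particular each $R$ contains an outer component. We have
\[
g - 1 = \sum_Q \bigl(p_a(Q) - 1\bigr) + \sum_R \bigl(p_a(R) - 1 + t(R)\bigr),
\]
and $p_a(Q) \geq 1$ because $Q$ dominates $E$. The image cycle of $f$ is determined by the curves $A_i$, so the image of $B$ in $\prod B_i$ has dimension at least $g-1$. Therefore
\begin{align*}
g-1 \leq \sum_i \dim B_i \leq \sum_i (h_i - 1 + \bar t_i) &\leq \sum_i (g_i - 1 + t_i) \\
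&\leq \sum_R \bigl(p_a(R) - 1 + t(R)\bigr) \leq g-1,
\end{align*}
and equality holds throughout.

The last equality says that each block has arithmetic genus one, which gives (i). The one before says that each $R$ contains a single outer component $C_i$ and that $p_a(R) = g_i$. Stability then forces $R = C_i$ to be smooth. Next, $h_i = g_i$ and $\bar t_i = t_i$. This proves (ii), and shows that $C_i \to \tilde A_i$ is totally ramified at the points of $T_i$. The Riemann--Hurwitz formula now gives (iii). The first two equalities give (iv), since the pullback of forms is an injection between spaces of dimension $g_i - 1 + t_i$.
\end{proof}

\begin{eg}
For plane quartics, $C$ is the union of the cubic $E$ and a line, glued at $g$ points. When $g=3$ the line is general. When $g=1$ it is rigid, and its remaining intersections with $E$ are absorbed by tangency or by points of $D$. For plane sextics of genus one, the proposition also allows $C$ to be an \'etale double cover of $E$.
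\end{eg}

\subsection{Regularity of the limit}

The map $f$ may contract components and may cover others several times. Nevertheless its deformations are unobstructed.

\begin{prop}\label{prop:regular}
The map $f$ is regular.
\end{prop}

\begin{proof}
Let $s \in \Ob(f)$. The main task is to show that $s$ vanishes on each outer component $C_i$. We use the two-form $\Omega$ and the local coordinates $(x,y)$ of Appendix~\ref{sec:forms}.

We begin with a general remark. On $C_i$, the meromorphic section
\[
\theta = \Omega(\,\cdot\,, df) = \frac{y'(z)\,dx - x'(z)\,dy}{y}\otimes dz
\]
of $f^*\Omega^1_X \otimes K_{C_i}$ annihilates the tangent direction, as does $s$. Hence $s = \varphi\,\theta$ for a meromorphic function $\varphi$. A tangent vector $\sigma$ to $B_i$ is locally represented by holomorphic sections $\tilde\sigma$ of $f^*T_X$. So $\langle s, \tilde\sigma\rangle = \varphi\,\eta(\sigma)$ has at most simple poles on $T_i$ and no others. By Proposition~\ref{prop:shape}(iv), multiplication by $\varphi$ preserves $H^0(K_{C_i}(T_i))$. If this space is non-zero, the multiplication has an eigenvector, and so $\varphi$ is constant. Note also that at a point of contact order $w$ with $E$, the $dx$-component of $\theta$ has a simple pole with residue $w$.

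\emph{Case 1: $t_i \geq 2$.} For any two points of $T_i$ there is a form in $H^0(K_{C_i}(T_i))$ with residues $1$ and $-1$ at them. By Lemma~\ref{lem:forms}, the images of the points of $T_i$ therefore move along $E$ as $A_i$ moves in $B_i$, and they are distinct in general. Since $B$ dominates $\prod B_j$, they also differ from the images of the nodes on all other outer components. A contracted tree meeting $C_i$ would thus meet the rest of $C$ in only two points, contrary to stability. So every point of $T_i$ lies on the genus one component of a block. The residue of $s$ there is conormal to $E$. Its $dx$-component $w\varphi$ therefore vanishes, and $\varphi = 0$.

\emph{Case 2: $T_i = \{p\}$ and $g_i \geq 1$.} Here $C_i \to A_i$ is birational and $\varphi$ is constant. Suppose $\varphi \neq 0$. Then $\theta$ has a simple pole at $p$ and no other pole. So $p$ is the only point of $C_i$ over $E$, and its contact order is $w = d(A_i) \geq 2$. Moreover $x'(z)/y$ has at most a simple pole, so $x'$ vanishes at $p$.

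As $A_i$ is general in $B_i$, the same is true for all nearby members. The point $f(p)$ does not move, because the forms in $H^0(K_{C_i}(p)) = H^0(K_{C_i})$ have no residue. In the family we thus have $x = x_0 + O(z^2)$ with $x_0$ constant, and $y = z^w \cdot \text{unit}$. Formula \eqref{eq:eta} shows that every $\eta(\sigma)$ vanishes at $p$. But these forms fill $H^0(K_{C_i})$, which has no base point. Hence $\varphi = 0$.

\emph{Case 3: $T_i = \{p\}$ and $g_i = 0$.} If $A_i$ is free, then $f^*\Omega^1_X \otimes K_{C_i}(p)$ is a sum of line bundles of negative degree, and $s = 0$ on $C_i$. Otherwise $A_i$ is transverse to $E$ and misses $D$. Then $d(A_i) = \bar t_i = 1$, so $A_i$ is a $(-1)$-curve $L$.

Suppose that an outer component $C_j$ also has a node over the point $f(p) = L \cap E$. By Case 1 we have $t_j = 1$, so
\[
A_j|_E = w\, L|_E + \textstyle\sum_l a_l\, p_l
\]
for some $w \geq 1$ and $a_l \geq 0$. Lemma~\ref{lem:D}(i) and the inequality $d(A_j) < n$ force all $a_l$ to vanish. Since $\Pic(X) \to \Pic(E)$ is injective, $A_j \sim wL$, and hence $A_j = L$.

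It follows that the connected component of $f^{-1}(L)$ containing $C_i$ consists of covers of $L$, of total degree $m$ say, and possibly one contracted tree. It meets the rest of $C$ in a single point. That point is on the genus one component of a block, which is transverse to $L$. Lemma~\ref{lem:cons} gives $1 - m \geq 0$. Thus $C_i \cong L$, and by stability it is attached directly to the genus one component. On $C_i$, the section $s$ lies in a line bundle of degree zero. Its residue is conormal to both $L$ and $E$, so it vanishes. Hence $s = 0$ on $C_i$.

We have shown that $s$ vanishes on all outer components. By the residue theorem it then vanishes on the contracted trees, and it has no poles on the genus one components. There it is a section of a line bundle of negative degree, by Lemma~\ref{lem:reg}(iii). So $s=0$.
\end{proof}

\subsection{\'Etale covers along an anticanonical pencil}

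We next study a genus one component of a block on its own. Let $\tilde E \to E$ be a connected \'etale cover of degree $k$. The map $\tilde E \to X$ is an immersion, hence regular. So it lies on a unique component $\mcn$ of $\Mbar_1(X,-kK)$, and $\dim \mcn = kK^2$.

\begin{prop}\label{prop:cover}
The general point of $\mcn$ is birational onto its image. For every nodal anticanonical curve $E_0$, the component $\mcn$ contains a regular map $\tilde E_0 \to E_0 \subset X$ with the following properties.
\begin{itemize}
\item[(i)] The curve $\tilde E_0$ is a cycle of rational curves with transverse nodes, and the map is \'etale over the smooth locus of $E_0$.
\item[(ii)] A general deformation of the map which preserves one chosen node is birational onto its image.
\end{itemize}
\end{prop}

\begin{proof}
Maps near $\tilde E \to X$ are immersions. If such a map has degree $m \geq 2$ onto its image, it is an \'etale cover of a genus one curve of degree $kK^2/m$. By Corollary~\ref{cor:dim} these covers have at most $kK^2/m$ moduli. This proves the first claim.

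Choose a basis $\gamma,\delta$ of $H_1(E,\Z)$ in which $H_1(\tilde E,\Z) = \langle b\gamma, a\delta\rangle$ with $b \mid a$. Then $ab = k$, and $a \geq 2$ if $k \geq 2$. By Lemma~\ref{lem:anti}(ii), we can move $E$ through smooth anticanonical curves towards $E_0$ so that $\gamma$ is the vanishing cycle. The cover follows along and stays in $\mcn$. Near $E_0$ the curves are $\C^*/q^{\Z}$, and the covers are $\C^*/(q^{a/b})^{\Z}$, mapping by $z \mapsto z^b$. The stable limit $\tilde E_0$ is a cycle of $a$ rational curves, each mapping to the normalization of $E_0$ by $z \mapsto z^b$. At every node the two branches go to the two different branches of $E_0$. This gives (i). By Lemma~\ref{lem:reg}(iii), an element of the obstruction space has no poles, and on each component it is a section of a line bundle of degree $-bK^2 + 2b - 2 < 0$. So the map is regular.

For (ii) we may assume $k \geq 2$. The deformations preserving one node have dimension $kK^2 - 1$. Normalizing that node is a finite-to-one operation, since its two branches have different images. We obtain a $(kK^2-1)$-dimensional family of maps $\p^1 \to X$.

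Suppose that these have degree $m \geq 2$ onto rational curves $A$ of degree $e = kK^2/m$. Counting moduli gives $me - 1 \leq (e-1) + (2m-2)$, so $e \leq 2$. As $A$ is proportional to $-K$, this forces $K^2 = 2$ and $A \in |-K|$. The curves $A$ are then nodal anticanonical curves near $E_0$, and our maps lift to their normalizations. Passing to the limit, the chain obtained by normalizing the chosen node of $\tilde E_0$ lifts to the normalization of $E_0$. This is impossible: as $a \geq 2$, the chain has a node joining the two branches of $E_0$.
\end{proof}

\subsection{Regeneration}

We now carry the node of Proposition~\ref{prop:cover} back to the component $\mcz$.

\begin{thm}\label{thm:regen}
Every Severi component $\mcz$ of genus $g \geq 1$ contains a regular map from an irreducible curve with exactly one node, which is birational onto its image. The normalizations of such maps in $\mcz$ are dense in some component of $\mcm_{g-1}(\beta)$.
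\end{thm}

\begin{proof}
Let $f : C \to X$ be as above. By Proposition~\ref{prop:regular} it lies on no component of $\Mbar_g(X,\beta)$ other than $\mcz$, and its nodes can be smoothed independently. Let $\tilde E$ be the genus one component of a block, and let $R_1,\dots,R_r$ be the connected components of the closure of $C \setminus \tilde E$. We allow $r = 0$. By stability each $R_l$ contains an outer component.

Let $S$ be the locus of deformations of $f$ which preserve the nodes on $\tilde E$. A general point $f'$ of $S$ has smooth components $\tilde E', R_1',\dots,R_r'$, and its restriction to each is regular. Let $\mcn, \mcm_1, \dots, \mcm_r$ be the components of the spaces of stable maps containing these restrictions. The formula for the arithmetic genus gives
\[
\dim S = \dim \mcn + \textstyle\sum_l \dim \mcm_l .
\]
The image of $\tilde E'$ is close to $E$, and the images of the $R'_l$ are not. So there are only finitely many ways to glue the given pieces, and
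\begin{equation}\label{eq:dom}
S \dashrightarrow \mcn \times \mcm_1 \times \cdots \times \mcm_r
\end{equation}
is dominant. By Proposition~\ref{prop:cover}, the image of $\tilde E'$ occurs with multiplicity one in the image cycle of $f'$.

Suppose first that some $R_l$ meets $\tilde E$ in at least two points. Keep one of these nodes of $f'$ and smooth all the others. The domain becomes irreducible, and the map is birational by Lemma~\ref{lem:reg}(iv).

Now suppose that each $R_l$ meets $\tilde E$ once. Fix a general point $(R_1',\dots,R_r')$ of $\prod \mcm_l$, with image curves $\Gamma_l$. If $K^2=2$, no $\Gamma_l$ is the ramification curve, since a cover of that smooth curve deforms with it in $|-2K|$. By Lemma~\ref{lem:anti}(i), there is a nodal anticanonical curve $E_0$ which is transverse to each $\Gamma_l$, misses the branch points of $R'_l \to \Gamma_l$, and misses the intersections of distinct curves $\Gamma_l$.

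By \eqref{eq:dom} and the properness of the spaces of pointed stable maps, the closure of $S$ contains a map $f_0$ with pieces $\tilde E_0, R'_1,\dots,R'_r$. We check that no contracted component arises in this limit. The attaching points do not tend to nodes of $\tilde E_0$, because the node of $E_0$ lies on no $\Gamma_l$. If two attaching points collided, we would have $\Gamma_l = \Gamma_{l'}$. As our point of $\prod \mcm_l$ is general, this would be the image of every member of $\mcm_l$ and $\mcm_{l'}$. But $\tilde E_0$ is transverse to this fixed curve, so two of its preimages cannot come together.

Thus $f_0 \in \mcz$ has only transverse nodes, and it is regular by Lemma~\ref{lem:reg}(iii) and Proposition~\ref{prop:cover}. By transversality, every small deformation of $\tilde E_0$ extends to one of $f_0$. Deform $\tilde E_0$ as in Proposition~\ref{prop:cover}(ii). Its image then has multiplicity one in the image cycle. Smoothing the $r$ attaching nodes gives the required map.

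Finally, the deformations of this map which preserve its node have dimension $n+g-2$, and normalization is finite-to-one on them. By Corollary~\ref{cor:dim} their normalizations are dense in a component of $\mcm_{g-1}(\beta)$.
\end{proof}

\section{Irreducibility}\label{sec:irred}

In this section we derive Theorem~\ref{thm:intro} from Theorem~\ref{thm:regen}. The argument splits off a smooth rational curve of degree two or three and compares the ways in which it can be attached. Its starting point is the following theorem.

\begin{thm}[Testa \cite{Testa}]\label{thm:testa}
On a del Pezzo surface with $K^2 \geq 2$, each space $\mcm_0(\beta)$ is irreducible or empty.
\end{thm}

\subsection{Moving the nodes}

Let $C_0 \in |\beta|$ be a nodal curve and $\Sigma$ a set of its nodes. Write $C_0^\Sigma$ for the curve obtained by normalizing all the nodes outside $\Sigma$. If it is connected, the map $C_0^\Sigma \to X$ is regular by Lemma~\ref{lem:reg}(iii). Its smoothings are birational onto nodal curves, with one node near each node of $C_0$ outside $\Sigma$. So it lies on a unique Severi component.

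\begin{lem}\label{lem:add}
Suppose that $\mcm_{g-1}(\beta)$ is irreducible and that $C_0^\Sigma$ is connected of arithmetic genus $g-1$. Then each Severi component $\mcz$ of genus $g$ contains $C_0^{\Sigma \cup \{x\}}$ for some node $x \notin \Sigma$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:regen}, a dense open set of maps in $\mcm_{g-1}(\beta)$ are normalizations of one-nodal maps in $\mcz$. Choose a sequence of them converging to $C_0^\Sigma$. The two points glued in each one-nodal map lie over a node of its image. Along a subsequence these nodes converge to some $x \notin \Sigma$, and the one-nodal maps converge to $C_0^{\Sigma\cup\{x\}}$.
\end{proof}

The next lemma trades a node of one curve for an intersection with another.

\begin{lem}\label{lem:exchange}
Let $A$ be an integral nodal curve of geometric genus $h$ with a node $y$. Let $F \neq A$ be an integral nodal rational curve of degree at least two, which has $y$ as a smooth point. Join the three points over $y$ in the normalizations $\tilde A$ and $\tilde F$ by a contracted $\p^1$. The resulting map is regular, and its Severi component contains maps of both of the following kinds:
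\begin{itemize}
\item[(i)] general deformations of $\tilde A$ and $\tilde F$, glued at two points;
\item[(ii)] a general deformation of $\tilde F$, glued at one point to the normalization of a general curve in a component of $V_{h+1}([A])$.
\end{itemize}
\end{lem}

\begin{proof}
On $\tilde F$, an element $s$ of the obstruction space is a section of a line bundle of degree $1 - d(F) < 0$. So it vanishes there. Its residues at the two points of $\tilde A$ are then opposite, and they are conormal to the two branches of $A$ at $y$. Hence they vanish, and $s = 0$.

Smoothing the node on $\tilde F$ gives (i), and smoothing the two nodes on $\tilde A$ gives (ii). In each case the stratum has the same dimension as the space of pairs of curves, and maps to it with finite fibers. So the pair is general.
\end{proof}

Conic and line classes are defined in Appendix~\ref{sec:dp}.

\begin{lem}\label{lem:monodromy}
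Let $\Phi$ be a conic or line class. Let $\beta'$ be a conic class or a nef class of positive square, with $\iota = \Phi\cdot\beta' > 0$. Let $A$ be general in a component of $V_h(\beta')$. As $F$ varies in $|\Phi|$, the monodromy is transitive on the $k$-element subsets of $F \cap A$, except possibly when $K^2 = 2$, both classes are conic classes, $\Phi + \beta' = -2K$ and $k = 2$.
\end{lem}

\begin{proof}
The monodromy is transitive on points, because $A$ is irreducible and $|\Phi|$ has no base points. This settles the cases $k \in \{1,\iota-1,\iota\}$, so we may assume $\iota \geq 4$. If $\Phi$ is a line class, then $A$ maps birationally to a plane curve. The monodromy of its line sections is the full symmetric group \cite[Chapter III, \S1]{ACGH}.

Let $\Phi$ be a conic class, with fibration $\pi : X \to \p^1$. If $d(\beta') = 2$, then $\beta'$ is a conic class, since $\beta' = -K$ would give $\iota = 2$. The Hodge index theorem gives $2\iota \leq 16/K^2$. So $\iota = 4$, $K^2 = 2$ and $\Phi+\beta' = -2K$, which is the stated exception.

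Now let $d(\beta') \geq 3$. By Corollary~\ref{cor:dim}, the normalization $u : \tilde A \to X$ is an immersion with very ample normal bundle $N$, and $A$ misses the critical points of $\pi$. Put $\rho = \pi \circ u$ and let $R$ be its ramification divisor. The differential $d\pi$ identifies $N|_R$ with $\rho^*T_{\p^1}|_R$. Under this identification, a section of $N$ restricts to the first order variation of $\rho$ along $R$. Since $N$ is very ample, this variation can be prescribed on any subscheme of $R$ of length two.

As $A$ is general, the ramification indices of $\rho$, and any coincidences among its critical values, persist under deformation. At a point of index at least three, the variation would then be constant to first order. At two ramification points in one fiber, the variations would be equal. Both are impossible. So the monodromy of $\rho$ is transitive and generated by transpositions, and is the full symmetric group.
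\end{proof}

\subsection{The main theorem}

An integral curve on $X$ is a $(-1)$-curve, or has a conic class, or has a nef class of positive square. The Severi variety of a $(-1)$-curve is a point. So Theorem~\ref{thm:intro} follows from Corollary~\ref{cor:dim} and the next statement.

\begin{thm}\label{thm:main}
Let $\beta$ be a conic class or a nef class of positive square, and let $0 \leq g \leq p_a(\beta)$. Then $\mcm_g(\beta)$ is non-empty and irreducible, and its general member has nodal image.
\end{thm}

\begin{proof}
We use induction on $d(\beta)$. The statement is clear for conic and line classes. Suppose that $\beta$ is exceptional in the sense of Lemma~\ref{lem:split}. Then $p_a(\beta) = 1$. The curves of genus one form an open subset of $|\beta|$, and genus zero is covered by Theorem~\ref{thm:testa} and Lemma~\ref{lem:anti}(i).

Otherwise write $\beta = \Phi + \beta'$ as in Lemma~\ref{lem:split}. Put $\iota = \Phi\cdot\beta'$ and $q = p_a(\beta')$, so that $p_a(\beta) = q + \iota - 1$. For $1 \leq k \leq \iota$ and $0 \leq h \leq q$, consider the nodal curves $F \cup A$ with $F \in |\Phi|$ smooth and $A \in V_h(\beta')$. Let $\mcp(k,h)$ be the space of maps obtained by gluing $F$ to the normalization of such an $A$ at $k$ of their intersection points. These maps have genus $h+k-1$.

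By induction, $\mcp(k,h)$ is non-empty. Smoothing its members gives integral nodal curves of every genus from $0$ to $p_a(\beta)$. By induction and Lemma~\ref{lem:monodromy}, $\mcp(k,h)$ is irreducible, except possibly for $\mcp(2,0)$ when $K^2=2$ and $\beta = -2K$.

It remains to show that $\mcm_g(\beta)$ is irreducible. We use a second induction, on $g$, which starts with Theorem~\ref{thm:testa}. Let $g \geq 1$, and leave aside for the moment the case $K^2=2$, $\beta=-2K$, $g=1$. Put $h = \min(g-1,q)$ and $k = g-h$. Apply Lemma~\ref{lem:add} to a member of $\mcp(k,h)$. The added node is either a point of $F\cap A$ or a node of $A$, and in the second case we smooth it. Thus each Severi component of genus $g$ contains $\mcp(k+1,h)$ or $\mcp(k,h+1)$.

If $h = q$, then $A$ is smooth and only the first alternative occurs. The members of $\mcp(k+1,h)$ are regular, so there is only one component.

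If $h < q$, then $k=1$, and a general $A \in V_h(\beta')$ has a node $y$. We claim that $y$ lies on no $(-1)$-curve. If $d(\beta') = 2$, then $\beta' = -K$ has intersection number one with each $(-1)$-curve, and the claim follows. If $d(\beta') \geq 3$, the normal bundle of $\tilde A$ separates the two points over $y$, so $y$ moves in two dimensions. This proves the claim. Hence some smooth $F \in |\Phi|$ passes through $y$. By Lemma~\ref{lem:exchange}, $\mcp(2,h)$ and $\mcp(1,h+1)$ lie on the same Severi component. Again there is only one component.

Finally, let $K^2 = 2$, $\beta = -2K$ and $g=1$. Take two general nodal anticanonical curves $A$ and $F$. They meet transversally at two points. Glue their normalizations at one of these and apply Lemma~\ref{lem:add}. Each Severi component then contains a map from one of two families:
\begin{itemize}
\item[(a)] the normalizations of two nodal anticanonical curves, glued at both intersection points;
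\item[(b)] a smooth anticanonical curve, glued at one point to the normalization of a nodal one.
\end{itemize}
Both families are irreducible. For (a) this is Lemma~\ref{lem:anti}(i), and for (b) we use in addition that passing through a point is a linear condition on $|-K|$.

A general tangent line to the branch quartic crosses the quartic at another general point. Let $F$ be the preimage of this line, and let $A$ be the preimage of the tangent line at the second point. Then $F$ is smooth at the node of $A$ and passes through it. By Lemma~\ref{lem:exchange}, the families (a) and (b) lie on the same Severi component.
\end{proof}

\begin{cor}
Let $x_1,\dots,x_r \in \p^2$, with $r \leq 7$, be distinct points, no three on a line and no six on a conic. The integral plane curves of given degree and geometric genus, with given multiplicities at the points $x_i$, form an irreducible family if they exist.
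\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:intro} to the blow-up of the points.
\end{proof}

We close with the case $K^2 = 1$. There $V_0(-K)$ consists of twelve points when $X$ is general, so an exception must be made. Our argument also breaks down in Proposition~\ref{prop:regular}. Several anticanonical curves may be attached to one contracted tree over the base point of $|-K|$, and such a map can be obstructed. We have not overcome this difficulty. Testa's results in genus zero suggest the following statement.

\begin{conj}
On a general del Pezzo surface with $K^2=1$, every non-empty Severi variety other than $V_0(-K)$ is irreducible.
\end{conj}

\appendix

\section{Del Pezzo preliminaries}\label{sec:dp}

In this appendix we recall the geometry of $X$ and prove two lemmas, one on anticanonical curves and one on nef classes. For the standard facts we refer to \cite[Chapter 8]{Dolgachev} and \cite{Harbourne}.

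A \emph{conic class} is the class of a fiber of a conic bundle $X \to \p^1$. A \emph{line class} is the pullback of a line under a birational morphism $X \to \p^2$. These have degrees two and three.

The integral curves of negative square are the $(-1)$-curves, and they are the only integral curves of degree one. They generate the cone of curves unless $X$ is $\p^2$, $\p^1\times\p^1$ or $\mathbb{F}_1$. An integral curve of degree two has a conic class, or else $K^2=2$ and it is anticanonical. Every nef class is base point free. A nef class of square zero is a multiple of a conic class, and a nef class of positive square has a smooth connected general member.

The system $|-K|$ embeds $X$ if $K^2 \geq 3$. If $K^2 = 2$, it presents $X$ as a double plane branched along a smooth quartic, and the \emph{ramification curve} lies in $|-2K|$.

A rational curve with normalization $u : \p^1 \to X$ is \emph{free} if $u^*T_X$ is nef. The non-free rational curves lie in a countable union of proper closed subsets \cite[II.3.11]{Kollar}, so there are only countably many.

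\subsection{Anticanonical curves}

By a \emph{nodal anticanonical curve} we mean an integral member of $|-K|$ with one node.

\begin{lem}\label{lem:anti}
\mbox{}
\begin{itemize}
\item[(i)] The nodal anticanonical curves form an irreducible family. A general one misses any given finite set, and is transverse to any given integral curve other than the ramification curve.
\item[(ii)] The monodromy of the family of smooth anticanonical curves on $H_1(E,\Z)$ is $\mathrm{SL}_2(\Z)$. In particular it is transitive on primitive classes.
\item[(iii)] For very general $E \in |-K|$, the restriction $\Pic(X) \to \Pic(E)$ is injective, and $E$ is transverse to every non-free rational curve.
\end{itemize}
\end{lem}

\begin{proof}
The singular members of $|-K|$ form the dual variety of $X$ if $K^2 \geq 3$, and the dual of the branch quartic if $K^2=2$. In both cases a general pencil is a Lefschetz pencil. Blowing up its base points gives an elliptic surface of Euler number twelve. So it has twelve singular members, each with one node. These are irreducible, since $A\cdot(-K-A)$ is even for every class $A$. The discriminant is therefore an irreducible hypersurface of degree twelve, and its general point lies on none of finitely many given hyperplanes.

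Apart from finitely many hyperplanes, the members which are not transverse to a curve $\Gamma$ lie in the dual variety of the anticanonical image of $\Gamma$. By biduality this contains the discriminant only if the image is the branch quartic. This proves (i).

Statement (ii) holds for every elliptic Lefschetz fibration over $\p^1$ with a singular fiber \cite[Part II]{Moishezon}.

For (iii), suppose that a class $\alpha$ is trivial on all smooth members of a general pencil. Its pullback to the elliptic surface is a multiple of the fiber, since all fibers are irreducible. Intersecting with an exceptional curve of the blow-up gives $\alpha = 0$. So each non-zero class is trivial only on a proper closed set of smooth anticanonical curves, and $\Pic(X)$ is countable. The last claim follows from Bertini's theorem.
\end{proof}

\subsection{Splitting nef classes}

Call a class \emph{exceptional} if it is the pullback of $-K_{X'}$ under a birational morphism $X \to X'$, possibly the identity, to a del Pezzo surface with $K_{X'}^2 \in \{2,3\}$.

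\begin{lem}\label{lem:split}
Let $\beta$ be a nef class of positive square which is neither a line class nor exceptional. Then $\beta = \Phi + \beta'$, where $\Phi$ is a conic or line class, $\beta'$ is a conic class or a nef class of positive square, and $\Phi\cdot\beta' > 0$.
\end{lem}

\begin{proof}
We first show, by induction on the degree, that a non-zero nef class $\beta$ is either exceptional or the sum of a conic or line class and a nef class. After contracting $(-1)$-curves, we may assume that $\beta$ is positive on all of them. On $\p^2$, $\p^1\times\p^1$ and $\mathbb{F}_1$, every nef class is a sum of conic and line classes. Otherwise $X$ is a blow-up of $\p^2$, with the usual basis $H, e_1,\dots,e_r$ of $\Pic(X)$, and $\beta + K$ is nef.

If $\beta = -K$, then $\beta$ is exceptional when $r \geq 6$. When $r \leq 5$ it equals
\[
(H - e_1) + (2H - e_2 - \cdots - e_r).
\]
If $\beta \neq -K$, then by induction we need only consider the case where $\beta + K$ is exceptional. Put $T = 5H - 2(e_1 + \cdots + e_6)$. This is a line class, and $T - e_7$ is a conic class when $r = 7$. In a suitable basis, $\beta$ is one of
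\[
H + T, \qquad (H - e_7) + T, \qquad (H - e_7) + (T - e_7).
\]
This completes the induction.

Now let $\beta$ be as in the statement, and write $\beta = \Phi + \beta'$ with $\beta'$ nef. Then $\beta' \neq 0$, and $\Phi\cdot\beta' > 0$ by the Hodge index theorem. If $\beta' = m\Phi'$ for a conic class $\Phi'$ and $m \geq 2$, use instead the splitting $\beta = \Phi' + (\Phi + (m-1)\Phi')$.
\end{proof}

\section{Deformations of stable maps}\label{sec:def}

This appendix contains the deformation theory used above. The material is standard, and we include the short proofs to fix its precise form. See \cite{FP} for stable maps.

\subsection{Regular maps}

Let $f : C \to X$ be a stable map of genus $g$ and class $\beta$. A section of $f^*\Omega^1_X \otimes \omega_C$ has at most simple poles at the nodes. Its residues there are covectors on $X$, and they are opposite on the two branches.

\begin{defn}\label{defn:regular}
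Let $\Ob(f)$ be the kernel of
\[
df : H^0(C, f^*\Omega^1_X \otimes \omega_C) \longrightarrow H^0(C, \omega_C^{\otimes 2}).
\]
The map $f$ is \emph{regular} if $\Ob(f) = 0$.
\end{defn}

On a non-contracted component, the kernel of $df$ in $f^*\Omega^1_X$ is a line bundle, which we call the conormal bundle. A node is \emph{transverse} if both of its branches lie on non-contracted components and their conormal lines at the node are distinct.

\begin{lem}\label{lem:reg}
\mbox{}
\begin{itemize}
\item[(i)] At a regular map, $\Mbar_g(X,\beta)$ is smooth of dimension $d(\beta)+g-1$, and the smoothing parameters of the nodes are part of a coordinate system.
\item[(ii)] Regularity is an open condition, and it passes to connected subcurves.
\item[(iii)] Let $C'$ be the normalization of a non-contracted component, of degree $e$ and with ramification divisor of degree $r$. An element of $\Ob(f)$ with poles at no more than $t$ points of $C'$ restricts to a section of a line bundle of degree $-e + r + t$. It has no pole at a transverse node. In particular $f$ is regular if it is an immersion on each component and all its nodes are transverse.
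\item[(iv)] If some curve has multiplicity one in $f_*[C]$, then every nearby map with irreducible domain is birational onto its image.
\end{itemize}
\end{lem}

\begin{proof}
The obstructions to deforming $f$ along a deformation of $C$ lie in $H^1(C, f^*T_X)$. By Serre duality, regularity says that the space $H^1(C,T_C)$ of locally trivial deformations surjects onto this group. So the map from the deformation space of $f$ to the smoothing parameters of the nodes is smooth. Riemann--Roch gives the dimension, which proves (i).

Openness in (ii) is semicontinuity. Sections on a subcurve extend by zero.

For (iii), the tensor product of the conormal bundle with $K_{C'}$ has degree $-e+r$. A residue at a node lies in the conormal lines of both branches.

For (iv), the image cycle of a multiple cover is divisible, and so is any limit of such cycles.
\end{proof}

\begin{lem}\label{lem:cons}
Let $\Gamma \subset X$ be a curve, and let $f$ be a limit of maps $f_t$ from smooth curves whose images are not contained in $\Gamma$. Let $Q$ be a connected component of $f^{-1}(\Gamma)$, and let $w$ be the sum of the local intersection numbers with $\Gamma$ of the branches of $C$ which meet $Q$ and are not contained in it. Then the part of $f_t^*\Gamma$ near $Q$ has degree $\Gamma\cdot f_*[Q] + w$. In particular this number is non-negative.
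\end{lem}

\begin{proof}
Take a small neighborhood of $Q$, on whose boundary the equation of $\Gamma$ does not vanish. The degree of $f_t^*\mco(\Gamma)$ on this neighborhood, relative to that trivialization of the boundary, is independent of $t$. Both numbers compute it.
\end{proof}

\subsection{Logarithmic forms}\label{sec:forms}

Let $E \in |-K|$ be smooth, and let $\Omega$ be a two-form on $X$ with a simple pole along $E$ and no zeros. Near a point of $E$ there are coordinates $(x,y)$ with $E = \{y=0\}$ and $\Omega = dx \wedge dy/y$. The next lemma is a form of the bounds in \cite{AC, CH, Vakil}.

\begin{lem}\label{lem:forms}
Let $D \subset E$ be a finite set. Let $B$ be an irreducible subvariety of a linear system whose general point is an integral curve $A \neq E$. Let $u : \tilde A \to X$ be its normalization, of genus $h$, and put $T = u^{-1}(E\setminus D)$ and $t = |T|$. There is an injective linear map
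\[
\eta : T_A B \longrightarrow H^0(\tilde A, K_{\tilde A}(T)).
\]
At a point $p \in T$ of contact order $w$, the residue of $\eta(\sigma)$ is $w$ times the velocity of $u(p)$ along $E$. The form $\eta(\sigma)$ vanishes at every ramification point of $u$ which is not over $E$. In particular $\dim B \leq h - 1 + t$ if $t \geq 1$, and $\dim B \leq h$ if $t=0$.
\end{lem}

\begin{proof}
Near a general point of $B$, the normalizations form a smooth family. The preimage of $E$ consists of disjoint sections with constant multiplicities. A tangent vector $\sigma$ is locally represented by holomorphic sections $\tilde\sigma$ of $u^*T_X$, unique up to vectors tangent to the curve. Put $\eta(\sigma) = \Omega(\tilde\sigma, du)$. Away from $E$ this form is holomorphic, and it vanishes where $du$ does.

Near a section over $E$, choose a fiber coordinate $z$ with $y = z^w\cdot\text{unit}$. Then
\begin{equation}\label{eq:eta}
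\eta(\sigma) = \frac{\partial_\sigma x\,\partial_z y - \partial_z x\,\partial_\sigma y}{y}\,dz .
\end{equation}
This has at most a simple pole, with residue $w\,\partial_\sigma x|_{z=0}$. The residue is zero over $D$.

If $\eta(\sigma) = 0$, then $\sigma$ is a section of the normal bundle of the reduced curve $A$ which vanishes generically. So $\sigma = 0$.
\end{proof}

\begin{cor}\label{cor:dim}
Every component of $\mcm_g(\beta)$ has dimension $d(\beta) + g - 1$. If $d(\beta) \geq 2$, its general member is an immersion whose image misses any given finite set. The tangent space at that member is $H^0(N)$, where the normal bundle $N$ has degree $2g-2+d(\beta)$. This bundle is very ample if $d(\beta) \geq 3$.
\end{cor}

\begin{proof}
Deformation theory gives the lower bound on the dimension. For the upper bound, apply Lemma~\ref{lem:forms} with $D = \emptyset$ and with $E$ transverse to a general member, so that $t = d(\beta)$. It follows that $\eta$ is bijective. If $t \geq 2$, the system $|K_{\tilde A}(T)|$ has no base points, so $u$ is an immersion. Its normal bundle is $K_{\tilde A}(T)$, which is non-special and globally generated. The remaining claims follow.
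\end{proof}

\end{document}
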